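# Controlling linear and Lipschitz functions: the conjectures of Makai–Pach and Kupavskii–Pach–Tardos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the translative plank conjecture of Makai and Pach (1983) in every dimension $d\ge3$. The number of planks of width $w$ that guarantees a translative covering of the unit ball is $\Theta_d(w^{-1}\log(1/w))$. Planks of widths $1/(n(\log\log n)^\alpha)$ can always be translated to cover $\mathbb R^d$ if and only if $\alpha\le1/d$. We also consider the conjecture of Kupavskii, Pach and Tardos on sequences that control all Lipschitz maps $\mathbb R^m\to\mathbb R^d$. We prove it whenever $m<d$ and disprove it for $m=d=2$.

## 1. Introduction

Following Makai and Pach [MP], a sequence of points $(x_i)$ *controls* a class $\mathcal F$ of functions if one can choose values $y_i$ such that every $f\in\mathcal F$ satisfies $|f(x_i)-y_i|<1$ for some $i$. For linear functions and for Lipschitz maps, volume considerations give a necessary condition. In both cases this condition was conjectured to be sufficient.

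### Linear functions and planks

A *plank* of width $w$ and unit normal $u$ is a set $\{x\in\mathbb R^d:|u\cdot x-t|\le w/2\}$. A family of planks *permits a translative covering* of a set if its members can be translated so as to cover that set. Nonzero points $x_i$ control the linear functions on $\mathbb R^d$ exactly when planks orthogonal to the $x_i$, of widths $2/|x_i|$, permit a translative covering of $\mathbb R^d$.

The *translative plank conjecture* ([MP]; see also [BMP, §3.4]) is a converse to Tarski's plank problem. It states that planks of widths $w_i$ permit a translative covering of $\mathbb R^d$ whenever $\sum w_i=\infty$. Its equal-width form states that any $C_d/w$ planks of width $w$ permit a translative covering of the unit ball.

The conjecture holds in the plane, by Makai–Pach and Erdős–Straus. For $d\ge3$, Groemer [G] proved that $\sum w_i^{(d+1)/2}=\infty$ suffices. The best previous results are due to Kupavskii and Pach [KP1]. They showed that $O_d(w^{-1}\log(1/w))$ planks of width $w$ suffice for the ball, and that decreasing widths suffice for $\mathbb R^d$ if
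$$\limsup_{n\to\infty}\frac{w_1+\dots+w_n}{\log(1/w_n)}>0 .$$
The conjecture is listed as open for all $d\ge3$ in [KP2]. We show that it is false and that the logarithm is necessary.

**Theorem 1.** *Let $d\ge3$. There is $c_d>0$ with the following property. Take at most $c_dw^{-1}\log(1/w)$ planks of width $w$ in $\mathbb R^d$, with independent uniformly random normals. With probability tending to $1$ as $w\to0$, they permit no translative covering of the unit ball.*

For general widths put
$$h_k=2^{-2^k},\qquad I_k=\{i:h_{k+1}<w_i\le h_k\},\qquad W_k=\sum_{i\in I_k}w_i,\qquad \rho_k=2^{-k}W_k .$$

**Theorem 2.** *Let $d\ge3$ and $w_i\to0$.*

*(a) If $\sum_k\rho_k^d=\infty$, then every sequence of planks with these widths permits a translative covering of $\mathbb R^d$.*

*(b) If $\sum_k\rho_k^q<\infty$ for some $0<q<d$, then planks with these widths and independent uniformly random normals almost surely permit no translative covering of $\mathbb R^d$.*

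For $w_n=1/(n(\log\log n)^\alpha)$ we have $\rho_k\asymp k^{-\alpha}$. These widths therefore guarantee a translative covering **if and only if $\alpha\le1/d$**, although their sum diverges for every $\alpha$.

### Lipschitz maps

A sequence in $\mathbb R^m$ is *$d$-controlling* if it controls all Lipschitz maps $\mathbb R^m\to\mathbb R^d$. This property does not depend on the norms used. Kupavskii, Pach and Tardos [KPT] proved that it implies
$$\sup_{n\in\mathbb N} n^{-d}\,\#\{i:|x_i|\le n\}=\infty. \tag{1}$$
They conjectured that (1) is sufficient whenever $m\le d$. They proved this for $m=1$, and for other $m$ under a stronger, locally uniform density hypothesis.

**Theorem 3.** *(a) Some sequence in $\mathbb R^2$ satisfies (1) with $d=2$ but is not $2$-controlling.*

*(b) If $m<d$, a sequence in $\mathbb R^m$ is $d$-controlling if and only if it satisfies (1).*

The cases $m=d\ge3$ are not decided here. Nor are the width sequences that fall between the two parts of Theorem 2.

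### Methods

Theorem 1 and Theorem 2(b) use the smoothing property of the Radon transform in dimension at least three, as in Falconer [F] and Oberlin–Stein [OS]. We reweight the uncovered set, in the spirit of the distortion method for covering systems [BBMST]. If the planks cover, then some large subfamily has each member correlated with the rest. Analytic continuation shows that a small sample of the subfamily already detects these correlations. The sample then predicts too much about the other random normals. This use of a "fingerprint" is modelled on Kleitman–Winston [KW]. Theorem 2(a) is a short variation on the Rogers-type argument in [KP1].

## 2. Two estimates for hyperplane sections

In Sections 2 and 3, $d\ge3$, $\Omega=[0,1]^d$, and $\sigma$ is the uniform probability measure on $S^{d-1}$. A *dyadic number* is an integer power of $2$.

**Lemma 4.** *For every bounded measurable $g:\Omega\to\mathbb C$ there is a function $Hg:S^{d-1}\to[0,\infty]$ with $\int Hg\,d\sigma\le C_d\|g\|_2$ such that*
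$$\Big|\int_\Omega g(x)\varphi(u\cdot x-t)\,dx\Big|\le r^{1/2}\|\varphi\|_1\,Hg(u)$$
*for all $u,t$ and every bounded $\varphi$ supported in $[-r,r]$ with $\int\varphi=0$.*

*Proof.* Extend $g$ by zero. Let $g_u(s)$ be its integral over the hyperplane $u\cdot x=s$, and put $Hg(u)=\|g_u'\|_{L^2(\mathbb R)}$. The Fourier transform of $g_u$ is $\tau\mapsto\hat g(\tau u)$. Plancherel's theorem and polar coordinates give
$$\int (Hg)^2d\sigma=C\int|\hat g(\xi)|^2|\xi|^{3-d}d\xi\le C'(\|g\|_1^2+\|g\|_2^2)\le2C'\|g\|_2^2 .$$
The integral in the statement equals $\int(g_u(t+s)-g_u(t))\varphi(s)\,ds$, and $|g_u(t+s)-g_u(t)|\le|s|^{1/2}Hg(u)$. ∎

Let $\Lambda_r(s)=r^{-1}(1-|s|/r)_+$ and $\psi_r=\Lambda_r-\Lambda_{2r}$.

**Lemma 5.** *Let $0<r\le\frac12$ and $0<\varepsilon<1$, and let $E\subset\Omega$ be measurable. Put $T_E(u)=\sup_t|\int_E\psi_r(u\cdot x-t)\,dx|$. The supremum and the Lipschitz constant of $T_E$ are at most $C_dr^{-2}|E|$, and*
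$$\int T_E\,d\sigma\le C_{d,\varepsilon}\min\big(r^{1/2}|E|^{1/2},\ r^{-\varepsilon}|E|^{1-1/d}\big).$$

*Proof.* The first assertion is immediate, and the first bound on the integral follows from Lemma 4.

For the second bound, choose a measurable maximizer $t(u)$ and put $Y(x)=\int|\psi_r(u\cdot x-t(u))|\,d\sigma(u)$. Let $u_1,\dots,u_d$ be independent uniform unit vectors, and let $D=|\det(u_1,\dots,u_d)|$. Expanding $Y^d$ and changing variables gives
$$\int_\Omega Y^d\le C\,\mathbb E\min(D^{-1},r^{-d})\le Cr^{-d\varepsilon}\,\mathbb ED^{\varepsilon-1}.$$
The last expectation is finite. Indeed, $D$ is the product of the distances from each $u_j$ to the span of its predecessors, and each distance has a bounded conditional moment of order $\varepsilon-1$. Now apply Hölder's inequality to $\int T_E\,d\sigma\le\int_EY$. ∎

## 3. Random planks do not cover

**Proposition 6.** *Let $2\le q<d$. There is $c=c(d,q)>0$ with the following property. Take finitely or countably many planks with independent uniform normals $u_i$, such that all $w_i\le h_*$ and $\sum_k\rho_k^q\le c$. Then, with probability $1-o(1)$ as $h_*\to0$, uniformly in the widths, they permit no translative covering of $\Omega$.*

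### 3.1. Set-up

Define $\theta\in(0,1]$ by $q=2\theta+d(1-\theta)$, and put $\varepsilon=\theta/(4d)$. Fix a dyadic number $a\le1/(100d)$, and put $p=a/800$.

Let $\Delta=\{z\in\mathbb C:|z-1|\le1\}$. Map $\Delta$ conformally onto the unit disc with $p\mapsto0$. Hadamard's three-circles theorem then gives $\kappa=\kappa(p)\in(0,1)$ such that every polynomial $P$ satisfies
$$|P(1)|\le\Big(\max_{|z-p|\le p/2}|P(z)|\Big)^{\kappa}\Big(\max_\Delta|P|\Big)^{1-\kappa}. \tag{2}$$
Put $\gamma=\kappa\theta a/400$. Constants $C$ depend only on $d$ and $q$. We take $c$ sufficiently small, and then $h_*$ dyadic and sufficiently small. The letter $h$ denotes a dyadic number at most $h_*$.

Write $I(h)=\{i:w_i>h\}$ and $w(J)=\sum_{i\in J}w_i$. If $I_k$ meets $I(h)$, then $h_k>h$, that is, $2^k<\log_2(1/h)$. Since $W_k\le2^k$,
$$w(I(h))\le2\log_2(1/h)\le h^{-\gamma},\qquad |I(h)|\le h^{-1-\gamma}. \tag{3}$$
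We consider only nonempty blocks $I_k$. For these $h_k\le h_*^{1/2}$, so $\delta_k=h_k^a$ is a small dyadic number.

Call an offset $t_i$ *admissible* if $t_i\in w_i\mathbb Z$ and $|t_i|\le d$. The intersection of $\Omega$ with any translate of the $i$th plank lies in an open plank $\{|u_i\cdot x-t_i|<2w_i\}$ with $t_i$ admissible. It suffices to show that such open planks never cover $\Omega$.

For $i\in I_k$, define $\phi_i(x)=\varphi_i(u_i\cdot x-t_i)$, where
$$\varphi_i(s)=\begin{cases}1,&|s|<2w_i,\\ -2w_i/(\delta_k/2-2w_i),&2w_i\le|s|<\delta_k/2,\\ 0,&\text{otherwise.}\end{cases}$$
Then $|\varphi_i|\le1$, $\int\varphi_i=0$ and $\|\varphi_i\|_1=8w_i$. The negative part satisfies $\varphi_i^-\le10w_i\Lambda_{\delta_k}$. Moreover,
$$\int_\Omega|\phi_i|\le Cw_i,\qquad \int_\Omega|\phi_i\phi_j|\le Cw_ib_{ij},\quad\text{where } b_{ij}=\min\Big(1,\frac{w_j}{\sin\angle(u_i,u_j)}\Big). \tag{4}$$
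The product $\prod(1-\phi_i)$ is nonnegative and vanishes on all the open planks. Our aim is to show that it does not vanish identically.

### 3.2. Three properties of the normals

**(A)** *For every $k$, and every $1$-Lipschitz function $T$ on the sphere with $|T|\le1$,*
$$\Big|\sum_{i\in I_k}w_iT(u_i)-W_k\int T\,d\sigma\Big|\le\delta_k^4 .$$

To estimate the probability of this, partition the sphere into at most $C\delta_k^{-5d}\le Ch_k^{-1/20}$ cells of diameter at most $\delta_k^5$. For a cell $S$, the discrepancy $|\sum_{i\in I_k}w_i1_S(u_i)-W_k\sigma(S)|$ has expectation at most $(h_kW_k)^{1/2}$. The sum of the discrepancies thus has expectation at most $h_k^{2/5}$.

With probability at least $1-h_k^{1/5}$, this sum is at most $h_k^{1/5}$. In that case the error in (A) is at most $h_k^{1/5}+2W_k\delta_k^5\le\delta_k^4$.

**(B)** *For every $h$ we have $\sum b_{ij}^2\le h^{-7/8}$, where the sum is over distinct $i,j$ with $w_i,w_j\in(h,h^{1/2}]$.*

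Since $d\ge3$, the expectation of $(\sin\angle(u_i,u_j))^{-3/2}$ is finite. Hence $\mathbb Eb_{ij}^2\le Cw_j^{3/2}$. By (3), the sum has expectation at most $Ch^{-3/4-2\gamma}$. So (B) fails at a given $h$ with probability at most $h^{1/10}$.

For the third property, let $n\ge h^{-1+3\gamma}$ be an integer. An *$(h,n)$-fingerprint* consists of:

- a union $G$ of dyadic subcubes of $\Omega$ of side at least $h^{3a}$;
- disjoint sets $K,R\subset I(h)$ with $|K|\le pn$ and $|R|\le2pn$;
- admissible offsets $t_j$ for $j\in K\cup R$.

Together with the normals indexed by $K\cup R$, a fingerprint determines the functions
$$g_\zeta=1_G\prod_{j\in K}(1-p\zeta\phi_j)\prod_{j\in R}(1-\zeta\phi_j),\qquad\zeta\in\Delta .$$
Call the fingerprint *tame* if $\|g_\zeta\|_\infty\le h^{-\gamma}$ for all $\zeta\in\Delta$. Call a direction $u$ *exceptional* for it if the mean of $Hg_\zeta(u)$ over $\zeta\in\partial\Delta$ is at least $h^{-a/10}$.

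**(C)** *For all such $h,n$ and every tame $(h,n)$-fingerprint, fewer than $n/2$ indices $i\in I(h)\setminus(K\cup R)$ have an exceptional normal $u_i$.*

There are fewer than $h^{-3}$ pairs consisting of an index in $I(h)$ and an admissible offset. So the number of $(h,n)$-fingerprints is at most
$$2^{h^{-3ad}}h^{-9pn}\le h^{-10pn}=h^{-an/80}.$$
Fix one, and condition on the normals indexed by $K\cup R$. If it is tame, Lemma 4 and Markov's inequality show that its exceptional directions have measure at most $Ch^{a/10-\gamma}$.

The remaining normals are independent. The probability that at least $n/2$ of them are exceptional is therefore at most
$$\big(2e\,|I(h)|\,n^{-1}\cdot Ch^{a/10-\gamma}\big)^{n/2}\le\big(C'h^{a/10-5\gamma}\big)^{n/2}\le h^{an/40}.$$
Thus (C) fails at a given $h$ with probability at most $\sum_{n\ge h^{-1+3\gamma}}h^{an/80}\le h$.

Summing over $k$ and $h$, we see that (A), (B) and (C) hold with probability $1-o(1)$. **Fix normals with these properties, and fix arbitrary admissible offsets.** It remains to show that the open planks do not cover $\Omega$.

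### 3.3. Removing the crowded regions

**Lemma 7.** *There are sets $G_h\subset\Omega$, each a union of dyadic cubes of side at least $h^{3a}$, such that $|G_h|\ge\frac12$, $G_h\subset G_{2h}$ and $|G_{2h}\setminus G_h|\le h^{2\gamma}$, and such that*
$$\Big|\prod_{j\in I(h)}(1-z_j\phi_j)\Big|\le h^{-\gamma}\quad\text{on }G_h,\text{ for all }z_j\in\Delta. \tag{5}$$

Since $0\in\Delta$, the bound (5) also applies to subproducts. Boundaries of cubes are null and will be ignored.

*Proof.* Choose $\beta>0$ with $2\beta\sum_rr^\varepsilon=\gamma/200$, where the sum is over dyadic $r\le\frac12$. For dyadic $r\in[\delta_k,\frac12]$ put
$$D_{k,r}(x)=\sum_{i\in I_k}w_i\psi_r(u_i\cdot x-t_i),\qquad \lambda=\beta2^kr^\varepsilon,\qquad E=\{x\in\Omega:D_{k,r}(x)>\lambda\}.$$
By (A) and Lemma 5,
$$\lambda|E|\le\sum_{i\in I_k}w_iT_E(u_i)\le W_k\int T_E\,d\sigma+Cr^{-2}\delta_k^4|E| .$$
The last term is at most $\lambda|E|/2$, so $|E|\le C\rho_kr^{-\varepsilon}\int T_E\,d\sigma$. Lemma 5 now gives both
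$$|E|\le C\rho_k^2r^{1-2\varepsilon}\qquad\text{and}\qquad|E|\le C\rho_k^dr^{-2d\varepsilon}.$$
Taking the geometric mean with weights $\theta$ and $1-\theta$ yields $|E|\le C\rho_k^qr^{\theta/2}$.

The oscillation of $D_{k,r}$ on a cube of side $r^3$ is at most $CW_kr\le\lambda$, because $c$ is small. So every dyadic subcube of side $r^3$ that meets $\{D_{k,r}>2\lambda\}$ lies in $E$. Let $E_r$ be the union of these cubes over all $k$ with $\delta_k\le r$. Then $|E_r|\le Cc\,r^{\theta/2}$. Define
$$G_h=\Omega\setminus\bigcup_{r\ge h^a}E_r .$$
For small $c$, all assertions except (5) follow.

Suppose that $I_k$ meets $I(h)$. Then $\delta_k>h^a$, so on $G_h$ telescoping gives
$$\sum_{i\in I_k}w_i\Lambda_{\delta_k}(u_i\cdot x-t_i)\le W_k+\sum_{\delta_k\le r\le1/2}D_{k,r}(x)\le\frac{\gamma2^k}{100}.$$
Summing over these $k$, we get $\sum_{j\in I(h)}\phi_j^-\le\frac\gamma5\log_2(1/h)\le\frac\gamma2\ln(1/h)$. Finally, $|1-z\phi_j|\le\exp(2\phi_j^-)$ for $z\in\Delta$. This proves (5). ∎

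### 3.4. The main step

For $J\subset I(h)$ put
$$A_h(J)=\int_{G_h}\prod_{j\in J}(1-\phi_j),\qquad \mu(h)=\min_{J\subset I(h)}A_h(J).$$

**Lemma 8.** *For $h<h_*$ we have $\mu(h)\ge\mu(2h)-3h^\gamma$.*

*Proof.* Suppose not. We shall contradict (C).

*Step 1: a large correlated subfamily.* Choose $J\subset I(h)$ minimizing $A_h(J)+h^{2\gamma}w(J)$. By (3),
$$A_h(J)\le\mu(h)+h^\gamma<\mu(2h)-2h^\gamma .$$
On the other hand, Lemma 7 gives $A_h(J\cap I(2h))\ge\mu(2h)-h^\gamma$. By (4) and (5), adding an index with $w_i\le2h$ changes $A_h$ by at most $Ch^{1-\gamma}$. Hence $J$ contains at least $h^{-1+3\gamma}$ such indices.

Let $J'=\{i\in J:w_i\le h^{1/2}\}$, $n=|J'|$ and $K=J\setminus J'$. Then $n\ge h^{-1+3\gamma}$, and (3) gives $|K|\le h^{-1/2-\gamma}\le pn$. For $i\in J'$ define the polynomial
$$P_i(z)=\frac1{w_i}\int_{G_h}\phi_i\prod_{j\in J\setminus\{i\}}(1-z\phi_j).$$
By the minimality of $J$,
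$$P_i(1)=\frac{A_h(J\setminus\{i\})-A_h(J)}{w_i}\ge h^{2\gamma}.$$

*Step 2: analytic continuation.* By (4) and (5), $|P_i|\le h^{-2\gamma}$ on $\Delta$. By (2), there is $\zeta_i$ with $|\zeta_i-1|\le\frac12$ and
$$|P_i(p\zeta_i)|\ge h^{4\gamma/\kappa}\ge\eta:=h^{a/100}.$$

*Step 3: sampling.* Form $R\subset J'$ by including each index independently with probability $p$. For $i\in J'$ put
$$Y_i=\frac1{w_i}\int_{G_h}\phi_i\prod_{j\in K}(1-p\zeta_i\phi_j)\prod_{j\in R\setminus\{i\}}(1-\zeta_i\phi_j).$$
Then $\mathbb EY_i=P_i(p\zeta_i)$.

Note that $p\Delta\subset\Delta$. By (4) and (5), changing whether $j$ belongs to $R$ changes $Y_i$ by at most $Ch^{-\gamma}b_{ij}$. The Efron–Stein inequality gives
$$\operatorname{Var}Y_i\le Ch^{-2\gamma}\sum_{j\in J'\setminus\{i\}}b_{ij}^2 .$$
By Chebyshev's inequality and (B), the expected number of $i\in J'$ with $|Y_i|<\eta/2$ is at most $C\eta^{-2}h^{-2\gamma-7/8}\le n/100$.

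By Markov's inequality we can therefore fix $R$ with $|R|\le2pn$ and with at most $n/4$ such indices. Then at least $n/2$ indices $i\in J'\setminus R$ satisfy $|Y_i|\ge\eta/2$.

*Step 4: the contradiction.* The sets $G_h,K,R$, with the given offsets, form an $(h,n)$-fingerprint. It is tame by (5).

Let $i$ be one of the indices just found, say $i\in I_k$. Since $h_k^2<w_i\le h^{1/2}$, we have $\delta_k\le h^{a/4}$. Since $i\notin R$, the number $Y_i$ is the value at $\zeta_i$ of the polynomial $\zeta\mapsto w_i^{-1}\int g_\zeta\phi_i$. Cauchy's formula and Lemma 4 give
$$\frac\eta2\le2\operatorname*{mean}_{\zeta\in\partial\Delta}\Big|\frac1{w_i}\int g_\zeta\phi_i\Big|\le16\,h^{a/8}\operatorname*{mean}_{\zeta\in\partial\Delta}Hg_\zeta(u_i).$$
As $\frac18-\frac1{100}>\frac1{10}$, the normal $u_i$ is exceptional. This holds for at least $n/2$ indices outside $K\cup R$, contradicting (C). ∎

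*Proof of Proposition 6.* The set $I(h_*)$ is empty, so $\mu(h_*)\ge\frac12$. By Lemma 8, $\mu(h)\ge\frac12-Ch_*^\gamma>0$ for every $h$. In particular $A_h(I(h))>0$, so the open planks indexed by $I(h)$ do not cover $\Omega$. By compactness, the whole family does not cover $\Omega$. ∎

### 3.5. Proofs of Theorems 1 and 2

*Theorem 1.* A family of $N$ planks of width $w$ occupies a single block, with $\rho_k\le2Nw/\log_2(1/w)$. Apply Proposition 6 with $q=2$, after rescaling a cube inscribed in the unit ball. ∎

*Theorem 2(b).* We may assume $q\ge2$. For small $h_*$, the planks of width at most $h_*$ satisfy the hypothesis of Proposition 6. With probability $1-o(1)$ they therefore cannot cover any translate of $\Omega$. The other planks are finitely many, so however they are placed, they miss some translate of $\Omega$. Let $h_*\to0$. ∎

*Theorem 2(a).* We claim that a nonempty block $I_k$ can cover a cube of side $s=c_0\min(1,\rho_k)$, where $c_0=c_0(d)\in(0,1)$ is small. This is clear if some $w_i\ge\sqrt d\,s$.

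Otherwise, centre the cube at the origin and choose the offsets independently and uniformly in $[-\sqrt d\,s,\sqrt d\,s]$. A given point $x$ of the cube satisfies $|u_i\cdot x-t_i|\le w_i/4$ with probability $w_i/(4\sqrt d\,s)$. The probability that this fails for every $i\in I_k$ is at most $\exp(-2^k/(4\sqrt d\,c_0))$.

The cube has an $(h_{k+1}/4)$-net with at most $\exp(C2^k)$ points. For small $c_0$, some choice of offsets therefore succeeds at every net point. The planks then cover the cube.

These cubes have infinite total volume, even after their sides are rounded down to dyadic numbers. Split them into infinitely many finite groups, each of total volume at least $1$. Placed greedily in decreasing order of size, the cubes of each group cover a unit cube. Thus they cover $\mathbb R^d$. ∎

## 4. A counterexample for Lipschitz maps of the plane

In this section $\Omega=[0,1]^2$. Vectors carry the Euclidean norm, and matrices carry the Hilbert–Schmidt norm and inner product.

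The next lemma moves the values of a map by up to $M\delta r$ at the points of a set of spacing about $r$. The cost in squared derivative is only $\delta^2$, however large $M$ is. Two facts make this possible: points in the plane have zero capacity, and a two-dimensional target lets us cancel the linear term.

**Lemma 9.** *For every $M\ge1$ there are $\delta_0\in(0,1)$ and a set $Z$, consisting of one point from each square $4\nu+[0,1]^2$ with $\nu\in\mathbb Z^2$, with the following property.*

*Let $0<\delta<\delta_0$. Let $f:\Omega\to\mathbb R^2$ be smooth with $|Df|^2\le\lambda$, where $1\le\lambda\le2$. For all sufficiently small $r>0$ there are unit vectors $e_z$, $z\in rZ\cap\Omega$, such that for any numbers $c_z\in[0,M]$ some smooth $\tilde f:\Omega\to\mathbb R^2$ satisfies*
$$|D\tilde f|^2\le\lambda+\delta^2,\qquad|\tilde f-f|\le r,\qquad|\tilde f(z)-f(z)-c_z\delta r\,e_z|\le\delta r .$$

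*Proof.* Put $\varepsilon=1/10$.

*Step 1: bumps of small energy.* Fix a smooth function $\chi$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For a unit vector $v$ and $L\ge1$ put
$$\psi_v(\xi)=(v\cdot\xi)\,\chi(L^{-1}\ln|\xi|).$$
Then $\nabla\psi_v(0)=v$. The Hessian vanishes outside the annulus $e^{-2L}\le|\xi|\le e^{-L}$, and its norm is at most $C/(L|\xi|)$ on the annulus. The square of this bound has integral $O(1/L)$ over the annulus. For large $L$ there is thus a smooth $\phi\ge0$, supported in the unit disc, with
$$\int\phi\le\varepsilon,\qquad M^2|D^2\psi_v|^2\le\phi\quad\text{for all unit }v .$$

Given a matrix $A$, write it as a scalar multiple of a matrix $B$ of operator norm $1$. Choose a unit vector $v$ with $|Bv|=1$. Let $\mathsf R$ be the rotation through $90^\circ$, and put $U_A=\mathsf RB\nabla\psi_v$. The matrix $A^T\mathsf RB$ is antisymmetric and $D^2\psi_v$ is symmetric. Hence
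$$\langle A,DU_A\rangle=0,\qquad M^2|DU_A|^2\le\phi,\qquad|U_A(0)|=1. \tag{6}$$

*Step 2: the set $Z$.* Let $P$ be a large integer. Take the points $4\nu+\omega_\nu$, where the $\omega_\nu$ are uniform in $[0,1]^2$, periodic in $\nu$ modulo $P$, and otherwise independent. Put $V(\xi)=\sum_{z\in Z}\phi(\xi-z)$. Then $\mathbb EV(\xi)\le\varepsilon$ for every $\xi$, and $V$ has a Lipschitz constant independent of $P$.

The integral of $V$ over a fixed segment of length $P$ is a sum of $O(P)$ independent, uniformly bounded variables. By Hoeffding's inequality, the average over that segment exceeds $2\varepsilon$ with probability exponentially small in $P$. Modulo periods, $O(P^3)$ segments approximate all segments of length $P$ closely enough to determine their averages to within $\varepsilon$.

So for large $P$ we can fix $Z$ such that all these averages are at most $3\varepsilon$. Then $V$ has average at most $6\varepsilon$ on every segment of length at least $P$.

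*Step 3: a corrector.* Let $p_1,p_2$ be the rows of $A$. Fix a smooth function $\vartheta$ with $\vartheta(s)=1/s$ for $s\ge\frac14$. Define $\Xi=(\Xi_1,\Xi_2)$ by
$$\Xi_j(\xi,A)=\vartheta(|A|^2)\,|p_j|^2\int_0^T(1-t/T)\,V(\xi+tp_j)\,dt .$$
This map is smooth, and periodic in $\xi$. For $|A|\ge\frac12$, integration by parts gives
$$V(\xi)+\langle A,D_\xi\Xi(\xi,A)\rangle=\sum_{j=1}^2\frac{|p_j|^2}{|A|^2}\cdot\frac1T\int_0^TV(\xi+tp_j)\,dt\le7\varepsilon. \tag{7}$$
For the inequality, note that rows with $|p_j|\ge P/T$ contribute at most $6\varepsilon$ in total. The other rows contribute at most $8(P/T)^2\max V$, which is at most $\varepsilon$ once $T$ is fixed large enough.

*Step 4: the perturbation.* Put $e_z=U_{Df(z)}(0)$ and
$$\tilde f(x)=f(x)+\delta r\sum_{z\in rZ\cap\Omega}c_zU_{Df(z)}\Big(\frac{x-z}r\Big)+\frac{\delta^2r}2\,\Xi\Big(\frac xr,Df(x)\Big).$$
The bumps have disjoint supports. The second and third inequalities of the lemma hold when $\delta_0$ is small.

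Write $A=Df(x)$. Then
$$D\tilde f(x)=A+\delta G+\tfrac12\delta^2D_\xi\Xi(x/r,A)+O_f(r),$$
where $|G|^2\le V(x/r)$ and $\langle A,G\rangle=O_f(r)$ by (6). If $|A|<\frac12$, then $|D\tilde f(x)|^2\le1$ for small $\delta$ and $r$. Otherwise (7) gives
$$|D\tilde f(x)|^2\le|A|^2+7\varepsilon\delta^2+O_M(\delta^3)+O_f(r).$$
This is at most $\lambda+\delta^2$ if $\delta_0$ is small in terms of $M$, and $r$ is then small in terms of $M$, $f$ and $\delta$. ∎

**Proposition 10.** *For every positive integer $W$ and all sufficiently large $n$ there is a finite sequence of at least $Wn^2/32$ points $x_i\in[0,n]^2$ with the following property. For any $y_i\in\mathbb R^2$, some $5$-Lipschitz map $F:[0,n]^2\to\mathbb R^2$ with $|F|\le n$ satisfies $|F(x_i)-y_i|\ge1$ for all $i$.*

*Proof.* Rescale the domain and the target by $1/n$. We then work in $\Omega$, and $F(x_i)$ must avoid a forbidden disc of radius $1/n$. Apply Lemma 9 with $M=4W$, and take an integer $N$ with $\delta=N^{-1/2}<\delta_0$.

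*The points.* For $k=1,\dots,N$ we define scales $r_k$ and $s_k=\delta r_k$, finite sets $Z_k$, and finite families $\mathcal F_k$ of smooth maps with $|Df|^2\le1+k/N$. Start with $\mathcal F_0=\{0\}$ and $s_0=1/10$.

Choose $r_k\le s_{k-1}/2$ small enough for Lemma 9 to apply to every $f\in\mathcal F_{k-1}$. Let $\mathcal F_k$ contain one map $\tilde f$ for each such $f$ and each choice of $c_z\in\{0,2,4,\dots,4W\}$. Let $Z_k$ consist of those $z\in r_kZ\cap\Omega$ for which the closed disc $B(z,s_k)$ misses all discs $B(z',s_j)$ with $z'\in Z_j$ and $j<k$.

As $r_k\to0$, the set $r_kZ$ equidistributes with density $r_k^{-2}/16$. Since $\pi/16<1/4$, we may require that the discs of each level have total area at most $1/(4N)$. The earlier discs then occupy area at most $\frac14$, so we may also require $|Z_k|\ge r_k^{-2}/32$. All the chosen discs are pairwise disjoint.

Let $n\ge1/s_N$. Put $\lceil Wn^2s_k^2\rceil\le2Wn^2s_k^2$ terms of the sequence at each $z\in Z_k$. The total number of terms is at least $Wn^2N\delta^2/32=Wn^2/32$.

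*The map.* Given the values $y_i$, we choose $f_k\in\mathcal F_k$ successively. At $z\in Z_k$, the forbidden discs have total area at most $2W\pi s_k^2$. Consider the $2W+1$ discs of radius $s_k$ centred at
$$f_{k-1}(z)+cs_ke_z,\qquad c=0,2,\dots,4W .$$
They have disjoint interiors, so one of them contains a point $y(z)$ that is not forbidden. Use the corresponding $c$ as $c_z$, and put $c_z=0$ for $z\notin Z_k$. This determines $f_k$.

At the end, every $z\in Z_k$ satisfies
$$|f_N(z)-y(z)|\le2s_k+\sum_{j>k}r_j\le3s_k .$$
Define
$$F(x)=f_N(x)+\sum_{k=1}^N\sum_{z\in Z_k}\Big(1-\frac{|x-z|}{s_k}\Big)_+\big(y(z)-f_N(z)\big).$$
The summands are $3$-Lipschitz and have disjoint supports, so $F$ is $(\sqrt2+3)$-Lipschitz. Also $|F|\le1$, and $F(z)=y(z)$ at every point of the sequence. ∎

*Proof of Theorem 3(a).* For $j=1,2,\dots$ apply Proposition 10 with $W=j$ and $n=n_j$, where $n_{j+1}\ge10n_j$. Translate the $j$th square by $(10n_j,0)$. The combined sequence has at least $jn_j^2/32$ terms of norm at most $12n_j$, so it satisfies (1).

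Given any values $y_i$, take on each square the map supplied by the proposition. The $j$th square has distance at least $8n_j$ from all earlier squares, and its map is bounded by $n_j$. The combined map is therefore $5$-Lipschitz. By Kirszbraun's theorem it extends to a $5$-Lipschitz map on $\mathbb R^2$, which no pair $(x_i,y_i)$ controls. ∎

Repeated points are allowed in [KPT], but they are not essential here. Moving each $x_i$ by at most $1/10$ preserves the conclusion with $\frac12$ in place of $1$, which is equivalent after scaling the target.

## 5. The case $m<d$

We prove Theorem 3(b). Necessity is [KPT, Theorem 1]. For sufficiency we use maximum norms and axis-parallel cubes.

Say that a finite sequence in a cube $Q\subset\mathbb R^m$ *guards* a cube $A\subset\mathbb R^d$ if it controls all $1$-Lipschitz maps $f$ with $f(Q)\cap A\ne\emptyset$.

**Proposition 11.** *Let $m<d$ and $\ell\ge1$. Any $C_d\ell^d$ or more points in a cube of side $\ell$ in $\mathbb R^m$ guard any cube of side $\ell$ in $\mathbb R^d$.*

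*Proof.* Put $\lambda_j=2^{j+d+1}$, $\ell_0=\ell$, $b_0=\lambda_0^{d+1}\ell$, and
$$\ell_{j+1}=\lambda_j^{-d-1}\ell_j,\qquad b_{j+1}=\lambda_j^{-d}b_j+2\ell_j .$$
By induction $b_j/\ell_j\ge\lambda_j^{d+1}$, because $b_{j+1}/\ell_{j+1}\ge\lambda_j^{d+2}\ge\lambda_{j+1}^{d+1}$. Consequently
$$b_{j+1}\le(1+2/\lambda_j)\lambda_j^{-d}b_j. \tag{8}$$
Let $J$ be the last index with $b_J\ge1$. Then $2\ell_J\le b_{J+1}<1$. Define
$$N_J=\lceil b_J\rceil^d,\qquad N_j=(\lambda_j^{d^2}+\lambda_j^{d^2-1})N_{j+1}\quad(j<J).$$

We claim that any $N_j$ points in a cube $Q$ of side $\ell_j$ guard any cube $A$ of side $b_j$. For $j=J$, cover $A$ by $N_J$ unit cubes and use their centres as the values. The error is at most $\frac12+\ell_J<1$.

Now let $j<J$. Divide $Q$ into cubes of side $\ell_{j+1}$. Since $m<d$, there are $\lambda_j^{m(d+1)}\le\lambda_j^{d^2-1}$ of them. Within each, form groups of $N_{j+1}$ points, leaving fewer than $N_{j+1}$ points unused. This produces at least $\lambda_j^{d^2}$ groups.

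Divide $A$ into $\lambda_j^{d^2}$ cubes of side $\lambda_j^{-d}b_j$, and enlarge each concentrically to side $b_{j+1}$. By induction, each enlarged cube can be guarded by its own group. If $f(Q)$ meets $A$, then all of $f(Q)$ lies in one enlarged cube, and the corresponding group controls $f$. This proves the claim.

Finally, $b_0\ge\ell$, and (8) gives
$$N_0\le(2b_0)^d\prod_{j\ge0}(1+2/\lambda_j)^{d+1}\le C_d\ell^d .\qquad∎$$

Now assume (1). For $L=1,2,\dots$ in turn, choose $n$ and finitely many unused points with $|x_i|\le n$, at least $C_d(2Ln)^d$ in number. This is possible because deleting finitely many points preserves (1).

Apply Proposition 11 to the points $Lx_i\in[-Ln,Ln]^m$, the cube $[-Ln,Ln]^d$, and the maps $x\mapsto f(x/L)$. It assigns values to the chosen points that control every $L$-Lipschitz $f$ with $|f(0)|\le L$. Every Lipschitz map belongs to one of these classes. This proves Theorem 3(b). ∎
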